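# The replica formula for structured sparse measurements: Application to the homology of random complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rigorous replica formulas for sparse inference problems rely on factor graphs whose connections are drawn essentially independently. We prove that this is unnecessary. The measurements may be sampled from any regular family of $K$-tuples with small relative codegrees, for instance the triangles of a complete graph or the arithmetic progressions of a cyclic group. For every finite prior and every channel, the conditional entropy per variable converges to the replica symmetric prediction, whatever the family. The case of noiseless linear measurements determines the Betti numbers and the homology threshold of the Linial–Meshulam random complex over every finite field. We also prove the conjecture of Łuczak and Peled on the absence of torsion throughout the subcritical regime, in every dimension, and show that in dimension two it fails throughout the supercritical regime.

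## 1 Introduction

The replica and cavity methods predict single letter formulas for the mutual information of Bayesian inference problems on sparse factor graphs. Barbier, Chan and Macris [1] carried the adaptive interpolation method of [2] over to this setting, and proved the prediction for parity measurements observed through an erasure channel. Other channels have been treated, under convexity or parity assumptions, by the rigorous cavity method [3, 4] and by spatial coupling [5]. For non-convex block models, Dominguez and Mourrat obtained a one-sided bound and a critical point representation [6, 7]. The noiseless case amounts to computing the rank of a sparse matrix, which is done over every field in [8].

All these proofs use the fact that the variables entering a measurement are chosen nearly independently, possibly within prescribed blocks or subject to prescribed degrees. The cavity heuristic does not. It uses only that the factor graph is locally a tree, and this holds for many ensembles in which two variables of a measurement determine all the others. For such ensembles one cannot add a single variable to the system, and the remainder of the usual interpolation has no sign.

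The best known example is the Linial–Meshulam complex [9]. In dimension two, the variables are the edges of a complete graph and the measurements are random triangles. Aronshtam and Linial [10] bounded the threshold for the appearance of top homology from above, and Linial and Peled [11] proved that this bound is exact over $\mathbb R$. Their proof is spectral, and they left the case of finite fields open. Experiments show a burst of very large torsion near the threshold [13]. Łuczak and Peled [12] conjectured that there is no torsion away from it.

In this work we prove the replica formula for all measurement designs of small codegree, with an arbitrary finite prior and an arbitrary channel (Theorem 2.2). The main new statement is that the design is asymptotically irrelevant. We then answer the finite field question, prove the torsion conjecture below the threshold, and disprove it above the threshold in dimension two (Theorem 2.4).

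The proof borrows from several sources. As in [1], the model is enriched by side observations adapted to the system. Here they vary from site to site, and they are selected by a maximum principle, following Mourrat [14] and [6]. Decorrelation by pinning goes back to Montanari [15], and Kozma and Samotij [16] used a related argument on hypergraphs. Spatial coupling is used as a proof technique as in [5], and Lemma 5.2 adapts the shift argument of [18]. The new ingredients are a factorization of the *laws* of the marginals along an arbitrary design, a comparison of every design with a symmetric one, and a determinant bound that treats all large primes at once.

Section 2 states the results and Section 3 collects two tools. Section 4 compares designs and is the core of the paper. Section 5 evaluates the common limit. The factorization lemma is proved in Section 6. Section 7 and the appendix treat linear measurements and random complexes.

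## 2 Setting and main results

### 2.1 Measurement designs

Fix $K\ge2$, a finite alphabet $\Sigma$, a prior $P_0$ of full support, and a channel $Q$ from $\Sigma^K$ to a standard Borel space. Put $L=\ln|\Sigma|$.

A *design* on $n$ sites is the law $\mathsf m$ of a tuple $A=(a_1,\dots,a_K)$ of distinct elements of $[n]$ such that each $a_i$ is uniform. Its *codegree* is
$$\delta(\mathsf m)=\max_{i\ne j}\ \max_{u,v}\ \mathbb P(a_j=v\mid a_i=u).$$
The codegree tends to zero in each of the following examples:

- uniformly random $K$-tuples, as in [1];
- oriented edges of any regular graph whose degree tends to infinity, however slowly;
- nonconstant $K$-term arithmetic progressions in $\mathbb Z/n\mathbb Z$, with $n$ prime;
- the $d+1$ facets, in random order, of a random $d$-simplex on $N\to\infty$ vertices.

The hidden variables $\sigma_1,\dots,\sigma_n$ are i.i.d. with law $P_0$. We observe $\mathrm{Poi}(\alpha n)$ conditionally independent measurements $(A,Y)$, where $A\sim\mathsf m$ and $Y\sim Q(\cdot\mid\sigma_A)$. Here $\sigma_A$ denotes the tuple $(\sigma_{a_1},\dots,\sigma_{a_K})$. In addition each variable is revealed, or *pinned*, with probability $1-e^{-p}$. The value $p=0$ is allowed. Writing $D$ for all the data, we study
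$$h_{\mathsf m}(\alpha,p)=\frac1nH(\sigma\mid D).$$

### 2.2 The replica symmetric formula

We identify a channel with input alphabet $\Sigma$ with the law of its posterior when the input has law $P_0$. These laws form the set $\mathcal X$ of probability measures on the simplex with barycentre $P_0$. It is convex and weakly compact. Write $\mu_\emptyset$ for the useless channel and $c_0$ for the perfect one.

Let $\mu\circledast c$ be the channel that observes its input independently through $\mu$ and $c$. Let $S(\mu)$ be the conditional entropy of the input of $\mu$ given its output. Set
$$J(\mu,c)=S(\mu)-S(\mu\circledast c),\qquad \Pi(\lambda c)=e^{-\lambda}\sum_{k\ge0}\frac{\lambda^k}{k!}\,c^{\circledast k}\qquad(\mu,c\in\mathcal X,\ \lambda\ge0).$$
We extend $J$ bilinearly to linear combinations of channels.

Let $s_1,\dots,s_K$ be i.i.d. with law $P_0$, let $Y\sim Q(\cdot\mid s)$, and let $O_i$ be an observation of $s_i$ through $\mu_i$. Define
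$$\Gamma(\mu_1,\dots,\mu_K)=I(s;Y\mid O_1,\dots,O_K).$$
Let $C_i(\mu_{-i})\in\mathcal X$ be the channel from $s_i$ to $(Y,(O_j)_{j\neq i})$. When all the $\mu_i$ equal $\mu$, we write $\Gamma(\mu)$ and $C(\mu)=\sum_iC_i(\mu_{-i})$. All these maps are continuous, and $\Gamma$ and $C_i$ are multilinear.

**Definition 2.1 (Replica symmetric functional).** The density evolution map and the replica symmetric functional are
$$T_{\alpha,p}(\mu)=\Pi\big(pc_0+\alpha C(\mu)\big),\qquad h^{\rm RS}_{\alpha,p}(\mu)=S(T_{\alpha,p}(\mu))+\alpha G(\mu),$$
where $G(\mu)=J(\mu,C(\mu))-\Gamma(\mu)$.

Call $\mathcal X_0\subset\mathcal X$ *admissible* if it is closed, convex, contains $\mu_\emptyset$ and $c_0$, and is stable under $\circledast$ and the $C_i$. The whole of $\mathcal X$ is admissible.

**Theorem 2.2 (The replica symmetric formula is exact for every design of small codegree).** *Let $\alpha,p\geq0$ and let $\mathcal X_0$ be admissible. Along any sequence of designs with $\delta(\mathsf m)\to0$,*
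$$h_{\mathsf m}(\alpha,p)\longrightarrow V(\alpha,p):=\max\big\{h^{\rm RS}_{\alpha,p}(\mu):\ \mu\in\mathcal X_0,\ T_{\alpha,p}(\mu)=\mu\big\}.$$

This theorem follows from Propositions 4.3 and 5.3.

### 2.3 Linear measurements and random complexes

Put
$$v_K(\alpha,p)=\max_{0\le x\le1}\Big\{e^{-p-\alpha Kx^{K-1}}+\alpha Kx^{K-1}-\alpha(K-1)x^K-\alpha\Big\}.\tag{1}$$
For $p=0$, the function being maximized is the erasure channel functional of [1].

**Theorem 2.3 (Rank formula).** *Let $\mathbb F$ be a finite field. Let $M$ have $n$ columns and $\mathrm{Poi}(\alpha n)$ i.i.d. rows. The support of a row has law $\mathsf m$, and its nonzero entries have an arbitrary law given the support. Append each unit row $e_u$ independently with probability $1-e^{-p}$. As $\delta(\mathsf m)\to0$,*
$$\frac1n\,\mathbb E\dim\ker M\longrightarrow v_K(\alpha,p).$$

The complex $Y=Y_d(N,c/N)$, $d\ge2$, has $N$ vertices and a complete $(d-1)$-skeleton. It contains each $d$-face independently with probability $c/N$. Define
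$$b_d(c)=\max_{0\le x\le 1}\Big\{e^{-cx^d}+cx^d-\frac{cd}{d+1}x^{d+1}-1\Big\},\qquad c_d^*=\sup\{c:b_d(c)=0\}.$$
These are the limiting real Betti number and the real threshold found in [11]. For instance $c_2^*\approx2.754$.

**Theorem 2.4 (Homology of random complexes).** *Let $N\to\infty$ with $d$ and $c$ fixed.*

*(a) For every field $\mathbb F$, $\dim H_d(Y;\mathbb F)/\binom Nd\to b_d(c)$ in probability.*

*(b) If $c<c_d^*$, then with high probability $H_{d-1}(Y;\mathbb Z)$ is torsion-free and, for all fields simultaneously, $H_d(Y;\mathbb F)$ is spanned by the boundaries of $(d+1)$-simplices contained in $Y$.*

*(c) If $d=2$ and $c>c_2^*$, then the probability that $H_1(Y;\mathbb Z)$ has an element of order two is bounded away from zero.*

Thus $c_d^*$ is the homology threshold over every field. The conjecture of [12] asserts torsion-freeness with high probability whenever $c$ stays away from $c_d^*$. Part (b) proves it below the threshold, and part (c) refutes it above.

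## 3 Two preliminary tools

### 3.1 Degradation inequalities

Write $\mu\preceq\mu'$ if $\mu$ is a degraded version of $\mu'$. By Blackwell's theorem this is the convex order on $\mathcal X$. It is therefore closed, and monotone sequences converge. Mixtures, $\circledast$ and the $C_i$ preserve it.

**Lemma 3.1.**

*(a) If $\mu\preceq\mu'$ and $c\preceq c'$, then $J(\mu,c'-c)\ge J(\mu',c'-c)\ge0$.*

*(b) The difference $\Gamma(\mu_1,\dots,\mu_K)-J(\mu_i,C_i(\mu_{-i}))$ does not depend on $\mu_i$. In particular $\Gamma$ is nonincreasing in each argument.*

*(c) If each $\mu_i(r)$ is nondecreasing in a real random variable $r$, then*
$$\mathbb E\,\Gamma(\mu_1(r),\dots,\mu_K(r))\le\Gamma(\mathbb E\mu_1(r),\dots,\mathbb E\mu_K(r)).$$

*Proof.* Generate the weaker outputs $O_\mu,O_c$ from the stronger ones. Then $J(\mu,c'-c)=I(s;O_{c'}\mid O_c,O_\mu)$, and the difference in (a) equals $I(O_{\mu'};O_{c'}\mid O_c,O_\mu)\geq 0$.

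By the chain rule, the difference in (b) is $I(s_{-i};Y\mid s_i,O_{-i})$.

For (c), let $r'$ be an independent copy of $r$. By (a),
$$J\big(\mu_1(r)-\mu_1(r'),\ C_1(\mu_{-1}(r))-C_1(\mu_{-1}(r'))\big)\le0 .$$
Taking expectations and using (b), we see that replacing $\mu_1(r)$ by its mean does not decrease $\mathbb E\Gamma$. Repeat for the other arguments. ∎

### 3.2 Pinning along a design

Give each site an independent Poisson clock of rate one, and let $R_s$ be the set of sites that have rung by time $s$. These sets are independent of everything else. Conditioning on $\xi_{R_s}$ includes conditioning on $R_s$. Write $A^i=\{a_j:j\ne i\}$.

**Lemma 3.2.** *Let $\tau(s)=K\sqrt{\delta(\mathsf m)}\,(1-e^{-s})^{-K/2}$.*

*(a) The laws of $(a_i,R_s)$ and $(a_i,R_s\cup A^i)$ are within $\tau(s)$ in total variation.*

*(b) For any random vector $\xi\in\Xi^n$, with $\Xi$ finite, and any data $F$,*
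$$\mathbb E_A\,I(\xi_{a_i};\xi_{A^i}\mid F)\le\frac1n\sum_uI(\xi_u;\xi_{R_s}\mid F)+\tau(s)\ln|\Xi| .$$

*Proof.* Put $\pi=1-e^{-s}$ and condition on $a_i$. The density of the law of $R_s\cup A^i$ with respect to that of $R_s$ is $\pi^{1-K}\,\mathbb P_A(A^i\subset R_s)$. Its second moment is $\mathbb E\,\pi^{-|A^i\cap\tilde A^i|}$, where $\tilde A$ is a conditionally independent copy of $A$. This is at most $1+K^2\delta(\mathsf m)\pi^{-K}$, which gives (a).

For (b), use $H(\xi_{a_i}\mid F,\xi_{A^i})\ge H(\xi_{a_i}\mid F,\xi_{R_s\cup A^i})$ and apply (a). ∎

By the chain rule and Pinsker's inequality, when the right side of (b) is small, the conditional law of $\xi_A$ given $F$ is on average close to the product of its marginals.

## 4 Comparison of designs

### 4.1 The $(t,x)$-interpolating model

Fix $\alpha,p$ and channels $c_0,c_1,\dots,c_q$. The interpolating model has $\mathrm{Poi}(tn)$ measurements, $0\le t\le\alpha$, and pins at rate $p$. In addition, each $\sigma_u$ is observed $\mathrm{Poi}(x_{u,j})$ times through $c_j$. The data $D$ are the unordered collection of all observations, with their locations and channel labels.

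Let $\Phi(t,x)=H(\sigma\mid D)/n$. Let $\nu_u$ be the posterior marginal of $\sigma_u$, and let $\mu_u\in\mathcal X$ be its law. Differentiating the Poisson weights gives
$$\partial_{x_{u,j}}\Phi=-\frac1nJ(\mu_u,c_j),\qquad \partial_t\Phi=-\mathbb E_A\,I(\sigma_A;Y\mid D),\tag{2}$$
where $(A,Y)$ is a fresh measurement.

Let $\mathbf e$ be the direction that increases every $x_{u,0}$ at unit speed. The function $s\mapsto\Phi(t,x+s\mathbf e)$ is convex, with slope in $[-L,0]$. The increase of its slope over $[0,\Delta]$ is
$$\gamma_\Delta(t,x)=\frac1n\sum_uI(\sigma_u;\sigma_{R_\Delta}\mid D).$$

The next lemma, proved in Section 6, takes the place of overlap concentration.

**Lemma 4.1 (Factorization).** *For every $\kappa>0$ there is $\gamma_0>0$ with the following property. For every $\Delta>0$ there is $\delta_0>0$ such that, whenever $\delta(\mathsf m)\le\delta_0$ and $\gamma_\Delta(t,x)\le\gamma_0$,*
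$$\big|\partial_t\Phi(t,x)+\mathbb E_A\Gamma(\mu_{a_1},\dots,\mu_{a_K})\big|\le\kappa .$$
*The constants do not depend on $n$, $t\leq\alpha$ or $x$. The statement also holds if each measurement carries a known mark, drawn jointly with $A$, that selects its channel from a fixed finite list. In that case $\Gamma$ refers to the selected channel.*

### 4.2 Linked designs

Call two designs *linked* if their sets of sites can be mapped onto a common finite set $B$ so that:

1. the two induced laws on $B^K$ coincide;
2. each design is invariant under a group of permutations whose orbits are the fibres of its map.

No bound on $|B|$ is assumed.

**Proposition 4.2.** *For every $\eta>0$ there is $\delta_0>0$ such that linked designs of codegree at most $\delta_0$ satisfy $|h_{\mathsf m}(\alpha,p)-h_{\mathsf m'}(\alpha,p)|\le\eta$.*

*Proof.* Fix $0<\kappa<1$. By compactness we can choose $c_1,\dots,c_q$ so that for every $c\in\mathcal X$ there is $j$ with
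$$\sup_\mu|J(\mu,c)-J(\mu,c_j)|\le\kappa.\tag{3}$$
Take side observations that are constant on fibres, $x=(x_{b,j})_{b\in B,\,j\le q}$. By symmetry the laws $\mu_u$ are constant on fibres too. Call them $\mu_b$ for $\mathsf m$ and $\mu'_b$ for $\mathsf m'$. The fraction $w_b$ of sites over $b$ is the same in both designs, so $\Phi(0,x)=\Phi'(0,x)$, where the prime refers to $\mathsf m'$.

Take $\gamma_0$ from Lemma 4.1. Below we choose $\Delta$ small in terms of $\kappa$ and $\gamma_0$, and then $\delta_0$.

*Step 1: averaging the second system.* Put
$$\bar\Phi(t,x)=\frac1\kappa\int_0^\kappa\Phi'(t,x+s\mathbf e)\,ds,\qquad\bar\mu_b=\frac1\kappa\int_0^\kappa\mu'_b(t,x+s\mathbf e)\,ds .$$
The average of $\gamma'_\Delta(t,x+s\mathbf e)$ over $s\in[0,\kappa]$ is at most $L\Delta/\kappa$. So Lemma 4.1 applies outside a fraction $L\Delta/(\kappa\gamma_0)$ of the values of $s$. The laws $\mu'_b$ are nondecreasing in $s$. For small $\Delta$, Lemma 3.1(c) therefore gives, at *every* $(t,x)$,
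$$\partial_t\bar\Phi\ge-\mathbb E\,\Gamma(\bar\mu_{b_1},\dots,\bar\mu_{b_K})-2\kappa.\tag{4}$$
Here $(b_1,\dots,b_K)$ has the common induced law.

*Step 2: adapting the side observations.* Define
$$\Omega(x)=\kappa\sum_bw_b\Big(\sum_jx_{b,j}-\ln x_{b,0}\Big)\geq 0,\qquad \Psi(t)=\max_x\big\{\Phi(t,x)-\bar\Phi(t,x)-\Omega(x)\big\}.$$
The maximum is attained because $\Phi$ and $\bar\Phi$ are bounded. At a maximizer, (2) and the first order conditions give
$$J(\bar\mu_b,c_j)-J(\mu_b,c_j)\le\kappa\quad\text{for all }b,j,\qquad S(\bar\mu_b)-S(\mu_b)=\kappa-\frac{\kappa}{x_{b,0}}.\tag{5}$$
By (3), $J(\bar\mu_b-\mu_b,c)\le3\kappa$ for every $c\in\mathcal X$. Changing one argument at a time and using Lemma 3.1(b), we obtain
$$\Gamma(\bar\mu_{b_1},\dots,\bar\mu_{b_K})-\Gamma(\mu_{b_1},\dots,\mu_{b_K})\le3K\kappa.\tag{6}$$

*Step 3: factorization at the maximizer.* By (5), $x_{b,0}\ge\kappa/(\kappa+L)$ for all $b$. Along $x+s\mathbf e$, $s\ge0$, the second derivative of $\bar\Phi+\Omega$ is therefore at most
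$$C_\kappa=\frac L\kappa+\frac{(\kappa+L)^2}\kappa .$$
Let $f(s)=\Phi(t,x+s\mathbf e)$. Maximality and the first order equality give $f(s)\le f(0)+\dot f(0)s+C_\kappa s^2/2$. Convexity gives $f(2\Delta)\ge f(0)+\Delta\dot f(0)+\Delta\dot f(\Delta)$. Hence $\gamma_\Delta(t,x)\le2C_\kappa\Delta$, which is at most $\gamma_0$ for small $\Delta$. Thus Lemma 4.1 applies to $\mathsf m$ at the maximizer.

*Step 4: integration.* The function $\Psi$ is Lipschitz. Where it is differentiable, its derivative equals $\partial_t\Phi-\partial_t\bar\Phi$ at any maximizer. By Step 3, (4) and (6), this is at most $3(K+1)\kappa$. Also $\Psi(0)\le L\kappa$. Testing $\Psi(\alpha)$ with $x=\kappa\mathbf e$ yields
$$h_{\mathsf m}(\alpha,p)-h_{\mathsf m'}(\alpha,p)\le 2L\kappa+3(K+1)\alpha\kappa+\kappa(\kappa-\ln\kappa).$$
Take $\kappa$ small and exchange the roles of the designs. ∎

### 4.3 Every design is linked to a symmetric one

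**Proposition 4.3 (Universality).** *As $\delta(\mathsf m)\to0$, the entropy $h_{\mathsf m}(\alpha,p)$ converges to a limit $h(\alpha,p)$ that does not depend on the sequence of designs.*

*Proof.* The designs on $[n]$ form a rational polytope, on which $h_{\mathsf m}$ and $\delta$ are continuous. We may thus assume that $\mathsf m$ is the uniform law on the rows of a $k\times K$ array, with repetitions allowed. Each column contains every site exactly $k/n$ times.

Define a design $\mathsf m^*$ whose sites are all the words of length $k$ with this composition. To sample from it, permute the rows of the array uniformly and read the $K$ columns. The columns are distinct and each is uniform.

Given the $i$-th column, the first row has law $\mathsf m$ conditioned on its $i$-th entry. Hence $\delta(\mathsf m^*)\le\delta(\mathsf m)$.

The map sending a word to its first letter carries $\mathsf m^*$ to $\mathsf m$. Its fibres are the orbits of the permutations of the other $k-1$ positions, and these permutations preserve $\mathsf m^*$. So $\mathsf m^*$ and $\mathsf m$ are linked, with $B=[n]$.

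Moreover $\mathsf m^*$ is invariant under all permutations of the $k$ positions, which act transitively on its sites. Any two designs $\mathsf m_1^*,\mathsf m_2^*$ are therefore linked, with $B$ a single point. Three applications of Proposition 4.2 show that $|h_{\mathsf m_1}-h_{\mathsf m_2}|\le3\eta$ whenever both codegrees are small. ∎

## 5 Evaluation of the limit

We may now compute $h(\alpha,p)$ on a design of our choice. In this section all channels belong to $\mathcal X_0$.

### 5.1 Derivatives of the replica prediction

Along affine paths, Poisson differentiation and Lemma 3.1(b) give
$$\frac d{ds}S(\Pi(c_s))=-J(\Pi(c_s),\dot c_s),\qquad\frac d{ds}G(\mu_s)=J\Big(\mu_s,\frac d{ds}C(\mu_s)\Big).\tag{7}$$
If $\mu_s$ is increasing, then $\frac d{ds}C(\mu_s)$ is a sum of differences $c'-c$ with $c\preceq c'$. Lemma 3.1(a) applies to such sums.

The fixed points of $T=T_{\alpha,p}$ form a compact set. It is nonempty, as one sees by iterating from $\mu_\emptyset$. So the maximum defining $V$ is attained.

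**Lemma 5.1.** *The function $V$ is Lipschitz in each variable. Where the derivatives exist, every maximizing fixed point $\mu$ satisfies*
$$\partial_\alpha V=-\Gamma(\mu),\qquad\partial_pV=-S(\mu).$$
*Moreover $V(0,p)=e^{-p}S(\mu_\emptyset)$, and $V(\alpha,p)\to0$ as $p\to\infty$.*

*Proof.* Suppose that $\mu\preceq T\mu$, and put $\mu_s=(1-s)\mu+sT\mu$. Then $\mu_s\preceq T\mu\preceq T\mu_s$, so
$$\frac d{ds}h^{\rm RS}(\mu_s)=\alpha J\Big(\mu_s-T\mu_s,\frac d{ds}C(\mu_s)\Big)\ge0.$$
If $T\mu\preceq\mu$, both signs reverse and the derivative is again nonnegative. In either case the iterates of $\mu$ converge monotonically to a fixed point, so $h^{\rm RS}(\mu)\le V$.

A fixed point at $(\alpha,p)$ is comparable with its image when one parameter is changed. Hence, for a maximizer $\mu$, the function $h^{\rm RS}_{\alpha',p'}(\mu)$ touches $V$ from below along both coordinate lines through $(\alpha,p)$. Its partial derivatives are uniformly bounded. By (7), at $(\alpha,p)$ they equal $-\Gamma(\mu)$ and $-S(\mu)$. This proves the first two claims.

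The value at $\alpha=0$ is immediate. As $p\to\infty$, all fixed points tend to $c_0$, and $S(c_0)=G(c_0)=0$. ∎

### 5.2 A spatially coupled recursion

Fix $w\ge2$ and a maximizing fixed point $\mu^*$. For a profile $(\mu_y)_{y\in\mathbb Z}$, put
$$\hat\mu_z=\frac1w\sum_{k=0}^{w-1}\mu_{z+k},\qquad f_y=pc_0+\frac\alpha w\sum_{k=0}^{w-1}C(\hat\mu_{y-k}).$$
Hold $\mu_y=\mu^*$ for $y\le0$. For $y\ge1$, iterate $\mu_y\leftarrow\Pi(f_y)$ starting from $\mu_\emptyset$.

The iterates increase, stay below $\mu^*$, and are nonincreasing in $y$. Their limit, again written $(\mu_y)$, satisfies $\mu_y\succeq\Pi(f_y)$ for all $y$, with equality for $y\geq1$. As $y\to\infty$, it decreases to a fixed point $\mu^{(w)}$ of $T$.

**Lemma 5.2 (Saturation).** *We have $h^{\rm RS}(\mu^{(w)})\ge V-\alpha KL/w$.*

*Proof.* Put $d_z=C(\hat\mu_z)-C(\hat\mu_{z+1})$, so that $f_y-f_{y+1}=\frac\alpha w\sum_kd_{y-k}$. By (7) and Lemma 3.1(a),
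$$S(\Pi(f_y))-S(\Pi(f_{y+1}))\le-J(\mu_y,f_y-f_{y+1}),$$
$$G(\hat\mu_z)-G(\hat\mu_{z+1})\le J(\hat\mu_{z+1},d_z).$$
Sum the first inequality over $y$, and $\alpha$ times the second over $z$. The left sides telescope, giving
$$h^{\rm RS}(\mu^*)-h^{\rm RS}(\mu^{(w)})\le\alpha\sum_zJ(\hat\mu_{z+1}-\hat\mu_z,d_z)=\frac\alpha w\sum_zJ(\mu_{z+w}-\mu_z,d_z).$$
Each term in the last sum is at most $J(\mu_\emptyset,d_z)$. These nonnegative bounds telescope to at most $KL$, which also justifies the rearrangements. ∎

Every limit point of $\mu^{(w)}$ as $w\to\infty$ is thus a maximizing fixed point. By Lemma 5.1, wherever the derivatives exist,
$$\Gamma(\mu^{(w)})\to-\partial_\alpha V,\qquad S(\mu^{(w)})\to-\partial_pV .\tag{8}$$

### 5.3 Lower and upper bounds

**Proposition 5.3.** *We have $h(\alpha,p)=V(\alpha,p)$.*

*Proof.* Split the sites into $w^2$ equal blocks indexed by $\mathbb Z/w^2\mathbb Z$. To draw $A$, choose a uniform index $z$ and then $K$ distinct uniform sites from the blocks $z,\dots,z+w-1$. For fixed $w$, this is a design whose codegree vanishes as $n\to\infty$. Reveal all variables in the blocks $-w+1,\dots,0$. This changes the entropy per variable by at most $L/w$.

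For a fixed depth $r$, the neighbourhoods of the $K$ sites of a fresh tuple converge, given their blocks, to independent Poisson trees. A site in block $y$ is the $i$-th entry of $\mathrm{Poi}(\alpha/w)$ measurements with index $y-k$, for each $i$ and each $0\le k<w$.

The posterior law of a root given its depth-$r$ tree is therefore obtained by $r$ steps of the recursion in Section 5.2, run on the ring with $c_0$ on the revealed blocks. By induction it dominates the corresponding iterate on $\mathbb Z$, for $1\le y\le w^2-w$.

Discarding data increases both $H(\sigma_u\mid D)$ and $I(\sigma_A;Y\mid D)$. Letting $n\to\infty$ and then $r\to\infty$, we get
$$\limsup_n\mathbb E_AI(\sigma_A;Y\mid D)\le\Gamma(\mu^{(w)}),\qquad\limsup_n\frac1n\sum_uH(\sigma_u\mid D)\le S(\mu^{(w)}).\tag{9}$$
These bounds hold for all values of the two parameters.

*Lower bound.* Integrate the first inequality of (9) over the measurement density, using (2), and let $w\to\infty$. Fatou's lemma and (8) give
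$$h(\alpha,p)\ge V(0,p)+\int_0^\alpha\partial_tV(t,p)\,dt=V(\alpha,p).$$

*Upper bound.* Integrate the second inequality over the pinning rate $s\in[p,\infty)$. The integrands are at most $Le^{-s}$, so in the same way
$$h(\alpha,p)\le-\int_p^\infty\partial_sV(\alpha,s)\,ds=V(\alpha,p).\qquad∎$$

## 6 Factorization of marginals: Proof of Lemma 4.1

There are two kinds of dependence to remove. The variables of a tuple may be correlated under the posterior, and their marginals may be correlated as functions of the data. Lemma 3.2 handles the first. For the second we show that marginals are stable under *arbitrary* small changes of the instance.

### 6.1 Stability of the marginals

Write $\gamma=\gamma_\Delta(t,x)$, and let $h_2$ be the binary entropy function.

**Lemma 6.1.** *Let $(\sigma,D)$ and $(\sigma',D')$ be any coupling of two copies of the interpolating model. Let $U$ be a random set of sites with $\mathbb E|U|\le\varepsilon n$, where $\varepsilon\le1/2$. Suppose that $\sigma=\sigma'$ outside $U$, and that $D$ and $D'$ agree on all observations whose support is not contained in $U$. Then*
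$$\frac1n\sum_u\mathbb E\|\nu_u-\nu'_u\|_1\le2\sqrt{2\gamma}+4\sqrt{\frac{2(h_2(\varepsilon)+2L\varepsilon)}\Delta}+2\varepsilon .$$

*Proof.* Let $Z=(U,\sigma_U,\sigma'_U)$, so that $H(Z)\le n(h_2(\varepsilon)+2L\varepsilon)$. Split $D$ into the observations $D_{\rm in}$ supported in $U$ and the rest, $D_{\rm out}$. Put $F=(Z,D_{\rm out})$, which is common to both copies. We claim that
$$I(\sigma;D\mid F)\le H(Z).\tag{10}$$

Fix a value $z=(U_0,s,s')$ of $Z$. The law of $(\sigma,D)$ given $Z=z$ has density at most $1/\mathbb P(Z=z)$ with respect to its law given $\sigma_{U_0}=s$. Under the latter law, the observations supported in $U_0$ are independent of $\sigma$ and the other observations. Mutual information is at most the relative entropy to any product law. Hence
$$I(\sigma,D_{\rm out};D_{\rm in}\mid Z=z)\le-\ln\mathbb P(Z=z),$$
and (10) follows.

Next, if $F_1$ is a function of $F_2$, differentiation in the pinning rate gives
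$$\int_0^\Delta\sum_uI(\sigma_u;F_2\mid F_1,\sigma_{R_s})\,ds=I(\sigma;F_2\mid F_1)-I(\sigma;F_2\mid F_1,\sigma_{R_\Delta}).$$
Take $F_2=(D,Z)$, with $F_1=D$ or $F_1=F$. In both cases the right side is at most $H(Z)$.

Let $s$ be uniform in $[0,\Delta]$, and pass successively through the conditionings
$$D,\qquad(D,\sigma_{R_s}),\qquad(D,Z,\sigma_{R_s}),\qquad(F,\sigma_{R_s}).$$
Pinsker's inequality yields
$$\frac1n\sum_u\mathbb E\big\|\nu_u-\mathbb P(\sigma_u=\cdot\mid F,\sigma_{R_s})\big\|_1\le\sqrt{2\gamma}+2\sqrt{\frac{2H(Z)}{\Delta n}} .$$
The same bound holds for the primed copy. Given $F$, the vectors $\sigma_{R_s}$ and $\sigma'_{R_s}$ determine each other. The final conditional laws for the two copies thus agree for $u\notin U$. ∎

### 6.2 Proof of Lemma 4.1

For a law $P$ on $\Sigma^K$, let $\iota(P)$ be the mutual information across $Q$ with input law $P$. This function is bounded and uniformly continuous, uniformly over a finite list of channels. By (2), $-\partial_t\Phi$ is the mean of $\iota$ at the posterior law of $\sigma_A$. We make three approximations, each with error at most $\kappa/3$.

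*Step 1: the posterior.* By Lemma 3.2(b) with $\xi=\sigma$, we may replace the posterior law of $\sigma_A$ by $\bigotimes_i\nu_{a_i}$. This requires $\gamma_0$ to be small in terms of $\kappa$, and $\delta_0$ to be small in terms of $\kappa$ and $\Delta$.

*Step 2: conditioning on a few marginals.* Partition the simplex into a finite set $\Xi$ of cells, of diameter small in terms of $\kappa$. Let $\xi_u$ be the cell containing $\nu_u$. Fix a large integer $k$, and a number $\rho>0$ to be chosen in Step 3.

The function $s\mapsto\frac1n\sum_uH(\xi_u\mid\xi_{R_s})$ is nonincreasing. So for some $s\le\rho$ it decreases by at most $\ln|\Xi|/k$ on $[s,s+\rho/k]$. Put $W=(R_s,\xi_{R_s})$.

Apply Lemma 3.2(b) with data $W$ and pinning rate $\rho/k$. For large $k$ and small $\delta_0$, the cells $\xi_{a_1},\dots,\xi_{a_K}$ are on average nearly independent given $W$. We may therefore draw the $\nu_{a_i}$ independently from their conditional laws given $W$.

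*Step 3: removing the conditioning.* Generate the instance from a vector $\omega$ of $2n$ independent coordinates. Each of the first $n$ contains one $\sigma_u$ together with its side observations. Each of the others contains $\mathrm{Poi}(t)$ tuples, with their marks and with uniform variables that generate the channel outputs. We have $I(\omega;W)\le\rho n\ln|\Xi|$.

Marton's inequality [17] states that a law at relative entropy $\mathcal D$ from a product law on $m$ coordinates can be coupled to it with expected Hamming distance at most $\sqrt{m\mathcal D/2}$. Apply it conditionally on $W$. We obtain a copy $\omega'$ of $\omega$, *independent of $W$*, that differs from $\omega$ in at most $\lambda n$ coordinates on average, where $\lambda=\sqrt{\rho\ln|\Xi|}$.

Let $U$ consist of the changed sites, together with all sites of those measurements, in either instance, that lie in a changed coordinate or touch a changed site. The degrees are $\mathrm{Poi}(Kt)$. By the Cauchy–Schwarz inequality, $\mathbb E|U|\le C\sqrt\lambda\,n$, where $C$ depends only on $K$ and $\alpha$.

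The hypotheses of Lemma 6.1 hold. Choosing $\gamma_0$ small in terms of $\kappa$, and $\rho$ small in terms of $\kappa$ and $\Delta$, makes $\frac1n\sum_u\mathbb E\|\nu_u-\nu'_u\|_1$ as small as we need. Given $W$, the marginal $\nu'_u$ has law $\mu_u$. Since each $a_i$ is uniform, we may replace the conditional law of $\nu_{a_i}$ by $\mu_{a_i}$.

The resulting mean of $\iota$ is $\mathbb E_A\Gamma(\mu_{a_1},\dots,\mu_{a_K})$. The constants are chosen in the order $\gamma_0,\Xi,k$, then $\rho$, then $\delta_0$. Only the last two depend on $\Delta$. ∎

## 7 Linear measurements and random complexes

### 7.1 Proof of Theorem 2.3

Let $\sigma$ be uniform on $\mathbb F^n$ and observe $(M,M\sigma)$. The conditional entropy is $\ln|\mathbb F|\cdot\mathbb E\dim\ker M$.

Suppose first that all nonzero entries equal one. The erasure channels form an admissible class. If $\mu$ reveals its input with probability $x$, then $C_i$ reveals it with probability $x^{K-1}$, and $\Gamma(\mu)=(1-x^K)\ln|\mathbb F|$. So $h^{\rm RS}/\ln|\mathbb F|$ is the function in (1). This class is totally ordered. By the proof of Lemma 5.1, its maximum over fixed points is therefore its maximum over all $x$. Theorem 2.2 gives the result.

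For general entries, compare $M$ with the all-ones model on the same design. Use the proof of Proposition 4.2 with $B=[n]$ and with pins as the only side observations, so that $q=0$. Lemma 4.1 applies, with the entries as marks.

Every posterior is uniform on an affine subspace. Hence all the laws $\mu_u,\mu'_u,\bar\mu_u$ are erasure channels. On these,
$$\Gamma(\mu_1,\dots,\mu_K)=\Big(1-\prod_ix_i\Big)\ln|\mathbb F|,$$
whatever the entries. Inequality (6) now follows directly from (5) with $j=0$. This was the only use of (3), so the rest of the proof is unchanged. ∎

### 7.2 Proof of Theorem 2.4(a)

Take as sites the $n=\binom Nd$ faces of dimension $d-1$, and as rows the boundaries of random $d$-faces. Then $K=d+1$, the nonzero entries are $\pm1$, and $\delta(\mathsf m)=1/(d(N-d))$.

For a suitable $\alpha_N\to\alpha=c/(d+1)$, the distinct faces among $\mathrm{Poi}(\alpha_Nn)$ samples form exactly $Y$. The dimension of $H_d(Y;\mathbb F)$ is the number of $d$-faces minus the rank of $M$.

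For a prime field, Theorem 2.3 shows that its mean divided by $n$ tends to $\alpha-1+v_K(\alpha,0)=b_d(c)$. Changing one face changes the dimension by at most one, so its variance is $O(n)$ by the Efron–Stein inequality. The rank of an integer matrix depends only on the characteristic, and characteristic zero is the theorem of [11]. ∎

### 7.3 All primes at once: Proof of Theorem 2.4(b)

Let $M$ be the integer boundary matrix above, without pins, and let $r$ be a fresh row.

**Lemma 7.1.** *If $\alpha<c_d^*/(d+1)$, the probability that $r$ lies in the row span of $M$ modulo some prime tends to zero.*

*Proof.* *Step 1: a fixed prime.* The probability of dependence modulo a prime $\ell$ is nondecreasing in the density $t$. It equals $1+\frac1n\frac d{dt}\mathbb E\dim\ker_{\mathbb F_\ell}M$. The function $b_d$ is nondecreasing by part (a), so $v_K(t,0)=1-t$ below the threshold. Integrating over a short interval to the right of $\alpha$ shows that this probability tends to zero.

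*Step 2: few coordinates vanish rationally.* For a set $R$ of sites, put
$$\Lambda(R)=\{z\in\mathbb Z^n:Mz=0,\ z_R=0\},\qquad g_u(R)=\gcd\{z_u:z\in\Lambda(R)\}.$$
Thus $g_u(R)=0$ when $z_u$ vanishes on $\Lambda(R)$. Let $u$ be a uniform site.

The only maximizer in the definition of $b_d(c)$, at $c=(d+1)\alpha$, is $x=0$. Indeed, a positive maximizer would satisfy $x=1-e^{-cx^d}$. The derivative in $c$ of the maximized function would then be $x^{d+1}/(d+1)>0$, contradicting $c<c_d^*$. It follows from (1) that $v_K(\alpha,s)=1-\alpha-s+o(s)$ as $s\downarrow0$.

Set $k(s)=\frac1n\mathbb E\operatorname{rank}\Lambda(R_s)$. Then $k(0)\ge1-\alpha$, and
$$1+k'(s)=\mathbb P(g_u(R_s)=0),$$
which is nondecreasing in $s$. Nullity over $\mathbb Q$ is at most nullity over $\mathbb F_2$. Theorem 2.3 therefore gives
$$\limsup_N\mathbb P(g_u(R_\rho)=0)\le\frac{v_K(\alpha,2\rho)-(1-\alpha)+2\rho}\rho=:\epsilon(\rho),\tag{11}$$
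and $\epsilon(\rho)\to0$ as $\rho\to0$.

*Step 3: few coordinates have a large divisor.* For an integer matrix $M_0$ with independent rows, let $\operatorname{ind}(M_0)$ be the index of its row lattice in its saturation. This is the greatest common divisor of its maximal minors.

The quotient of $\mathbb Z^n$ by that saturation is the dual of the integer kernel. In this quotient, $e_u$ is $g$ times a primitive vector, where $g$ is the greatest common divisor of the $u$-th coordinates of kernel vectors. If $g\neq0$, appending the row $e_u$ thus multiplies the index by $g$.

Start from a maximal rationally independent set of rows of $M$. Whenever the clock of a site $u$ rings and $g_u\ne0$, append $e_u$. At time $s$, the integer kernel is $\Lambda(R_s)$. By Hadamard's inequality the index never exceeds $K^{n/2}$. Taking the expectation of its logarithm gives
$$\int_0^\rho\mathbb E\ln\max\{g_u(R_s),1\}\,ds\le\tfrac12\ln K .$$
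So for any $\ell_0\geq2$ there is $s\in[\rho/2,\rho]$ with
$$\mathbb P(g_u(R_s)>\ell_0)\le\frac{\ln K}{\rho\ln\ell_0}.\tag{12}$$

*Step 4: large primes.* Let $A$ be the support of $r$, and suppose that $r$ is dependent modulo a prime $\ell>\ell_0$. Every $z\in\Lambda(R_s\cup A^1)$ then satisfies
$$\pm z_{a_1}=r\cdot z\equiv0\pmod\ell .$$
Hence $g_{a_1}(R_s\cup A^1)$ is zero or exceeds $\ell_0$.

Apply Lemma 3.2(a) conditionally on $M$. By (11) and (12), the probability that such a prime exists is at most
$$\epsilon(\rho)+\frac{\ln K}{\rho\ln\ell_0}+o(1).$$
Step 1 covers the finitely many primes up to $\ell_0$. Let $N\to\infty$, then $\ell_0\to\infty$, then $\rho\to0$. ∎

A *core* is a nonempty pure $d$-complex in which every $(d-1)$-face lies in at least two $d$-faces. We use the following result of Aronshtam, Linial, Łuczak and Meshulam [19, Theorem 4.1]. For every $c$ there is $\theta>0$ such that, with high probability, every minimal core of $Y$ with at most $\theta N^d$ faces of dimension $d$ is the boundary of a $(d+1)$-simplex.

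Call a $d$-face of $Y$ *dependent* if, modulo some prime, its boundary lies in the span of the boundaries of the other faces. The probability in Lemma 7.1 is monotone in the density, so it also tends to zero at density $\alpha_N$. By the Poisson (Mecke) formula, the expected number of dependent faces is $o(N^d)$.

A first moment count shows that, with high probability, no two simplex boundaries in $Y$ share a $d$-face. Choose one face from each.

Suppose that a cycle modulo some prime is not spanned by the simplex boundaries. Subtracting multiples of them, we obtain a nonzero cycle that avoids the chosen faces. Its support is a core containing no simplex boundary, so it has more than $\theta N^d$ faces. All these faces are dependent. By Markov's inequality, this has vanishing probability.

Thus, with high probability, the simplex boundaries form a basis of $H_d(Y;\mathbb F_\ell)$ for every prime $\ell$. They are also independent over $\mathbb Q$. The universal coefficient theorem gives
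$$\dim H_d(Y;\mathbb F_\ell)=\dim H_d(Y;\mathbb Q)+\dim\operatorname{Tor}\big(H_{d-1}(Y;\mathbb Z),\mathbb F_\ell\big).$$
The last term must vanish for every $\ell$, and the simplex boundaries span over $\mathbb Q$ as well. ∎

## Appendix A: Torsion above the threshold: Proof of Theorem 2.4(c)

Consider the Möbius band with triangles
$$126,\quad623,\quad234,\quad345,\quad451,\quad512 .$$
Its interior edges are $12,23,34,45,51,26$, and each triangle contains exactly two of them. Let $\zeta$ be the cycle $(1,2,3,4,5)$ and $\beta$ the boundary hexagon $(1,6,3,5,2,4)$. The boundaries of the six oriented triangles sum to $2\zeta-\beta$.

Call a labelled copy of the band in $Y$ *good* if no other triangle of $Y$ contains an interior edge, and $\beta$ is a rational boundary in $Y$. For a good copy, the indicator of the interior edges is a cocycle modulo two that takes the value one on $\zeta$. On the other hand, $\zeta$ is rationally trivial. So $\zeta$ has finite even order in $H_1(Y;\mathbb Z)$.

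Any $j$ triangles of the band span at least $j$ vertices. The number of copies in $Y$ therefore has bounded second moment. By the Cauchy–Schwarz inequality, it suffices to bound the expected number of good copies away from zero.

Fix six labelled vertices, and let $\mathcal U$ be the set of at most $6N$ triangles containing an interior edge. The probability that $Y\cap\mathcal U$ is exactly the band is at least $(c/N)^6(1-c/N)^{6N}$. It remains to show that, with probability bounded below, $\beta$ is a rational boundary in $Y\setminus\mathcal U$. This event is increasing, so we may lower $c$.

Fix $c_2^*<c_1<c$. For a triangle $f$, let $\mathcal E_f$ be the event that $\partial f$ is a rational boundary. The number of faces lying in a rational cycle is at least $\dim H_2(Y;\mathbb Q)$. By part (a), there is thus $\theta>0$ with $\mathbb P(\mathcal E_f)\ge\theta$ for all parameters in $[c_1,c]$ and all large $N$.

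By the mean value theorem and Russo's formula, there is a parameter $c'=c'(N)\in[c_1,c]$ at which
$$\sum_{f'}\mathbb P(f'\text{ is pivotal for }\mathcal E_f)=O(N).$$
By symmetry, each $f'$ sharing at most one vertex with $f$ is then pivotal with probability $O(1/N)$. We work at $c'$.

Let $f_1,\dots,f_6$ be the triangles of the cone over $\beta$ with a seventh vertex as apex. A graph of edge density $a$ has homomorphism density of six-cycles at least $a^6$. Apply this to the link of the apex in the set of triangles for which $\mathcal E_f$ holds. Symmetry and Jensen's inequality give
$$\mathbb P(\mathcal E_{f_1}\cap\dots\cap\mathcal E_{f_6})\ge\theta^6-o(1).$$

Finally, lower the probability of the triangles in $\mathcal U$ continuously from $c'/N$ to zero. The intermediate laws have density at most $(1-c'/N)^{-6N}=O(1)$ with respect to the original one. Only $O(1)$ triangles of $\mathcal U$ share two or more vertices with a given $f_i$. By Russo's formula, $\mathbb P(\mathcal E_{f_i})$ decreases by at most
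$$\frac{c'}N\big(O(1)+6N\cdot O(1/N)\big)=O(1/N).$$
So all six events hold in $Y\setminus\mathcal U$ with probability at least $\theta^6-o(1)$. They imply that $\beta$ is a rational boundary there. ∎
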